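\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{satz}{Theorem}[section]
\newtheorem{kor}[satz]{Corollary}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{pro}[satz]{Proposition}
\newcommand{\OF}{{\mathcal O}_F}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\D}{{\bf D}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\pf}{{\sc Proof:} }
\newcommand{\ep}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}{\bf Irreducible admissible ${\rm GL}_2(F)$-representations\\
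with infinite dimensional $(\varphi,\Gamma)$-module}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $F/\Qp$ be unramified of degree $d\ge2$, with $p\ge\max\{29,4d+7\}$. We construct irreducible admissible supersingular representations of ${\rm GL}_2(F)$ over $\Fb$ on which Breuil's generalization of Colmez' functor is infinite dimensional. So the finiteness theorem behind the mod $p$ Langlands correspondence for ${\rm GL}_2(\Qp)$ does not extend to ${\rm GL}_2(F)$. The examples can be chosen to contain any finite subdiagram of a certain supersingular constituent of a space of mod $p$ automorphic forms. The main tool is a Hodge--Newton filtration for a Frobenius operator of infinite rank which survives, in all degrees at once, small changes in the gluing of a representation along the Bruhat--Tits tree.

\medskip
{\it AMS 2020} Mathematics subject classification: 22E50, 11F80, 20E08
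\end{abstract}

\section{Introduction}

Let $F$ be an extension of $\Qp$ of degree $d<\infty$. For $F=\Qp$, Colmez \cite{Co} attached to each admissible mod $p$ representation of ${\rm GL}_2(F)$ of finite length a {\it finite dimensional} \'etale $(\varphi,\Gamma)$-module, and thereby a Galois representation. For $F\ne\Qp$ his construction has several generalizations, and in each of them finiteness is the difficulty. Schneider and Vign\'eras \cite{SV} left it open. Vign\'eras \cite{Vi} proved it for admissible representations of finite presentation, but supersingular representations are never of finite presentation if $F\ne\Qp$ (Schraen \cite{Sc}, Wu \cite{Wu}). Grosse-Kl\"onne \cite{GK} obtained finite generation over the Iwasawa algebra of a large group of tree automorphisms, and pointed out that finite generation over Fontaine's ring remained out of reach.

The generalization now in use is Breuil's functor $\D=D^\vee_\xi$ of \cite{Br}. Its value is by construction a projective limit of finite dimensional \'etale $(\varphi,\Gamma)$-modules. The local-global compatibility conjectures of Breuil, Herzig, Hu, Morra and Schraen are stated in terms of it. It is finite dimensional on subquotients of principal series \cite{Br}, and, for unramified $F$, on a category $\mathcal C$ of admissible representations which contains the Hecke eigenspaces in the cohomology of Shimura curves at generic Galois representations \cite{B1,B2,HW}. This leaves the question whether $\D(\pi)$ is finite dimensional for {\it every} admissible $\pi$ of finite length. Our main result (Theorem \ref{main}) is that it is not.\\

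{\bf Theorem:} {\it Let $F/\Qp$ be unramified of degree $d\ge2$, and let $p\ge\max\{29,4d+7\}$. There is an irreducible admissible supersingular representation $\pi$ of ${\rm GL}_2(F)$ over $\Fb$, with trivial central character, such that $\D(\pi)$ is infinite dimensional over $\Fb((X))$.}\\

The representation $\pi$ is obtained from a supersingular constituent $\pi_0$ of a Hecke eigenspace, and it can be made to contain any prescribed finite subdiagram of $\pi_0$. We do not treat ramified $F$ or small $p$, and we do not know if $\pi$ can be defined over a finite field.

It is not enough to make $\pi$ large. Each finite dimensional quotient of $\D(\pi)$ requires exact relations among certain vectors of $\pi$, and we need infinitely many such systems of relations in a single irreducible representation. We start with a representation $\Omega$ of ${\rm PGL}_2(F)$ which is injective over ${\rm PGL}_2(\OF)$ and is cut out of a patched module. It carries $2d$ commuting Hecke operators, and these make $\D(\Omega)$ infinite dimensional. But they also force all irreducible subquotients of $\Omega$ into $\mathcal C$. As in the work of Pa\v{s}k\=unas \cite{Pa1} and Breuil--Pa\v{s}k\=unas \cite{BP}, an automorphism $u$ of $\Omega$ which commutes with the Iwahori subgroup yields a new representation $\Omega_u$. In general the Hecke operators do not act on $\Omega_u$. Our second result (Theorem \ref{HN}) says that the $(\varphi,\Gamma)$-modules persist nevertheless. Let $\rk(\pi)\in{\mathbb Z}_{\ge0}\cup\{\infty\}$ be the generic rank of the graded dual of $\pi$ over the graded Iwasawa algebra of the upper unipotent subgroup.\\

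{\bf Theorem:} {\it If $u$ is close enough to the identity, then $\dim\D(\pi)\ge\rk(\pi)$ for every subquotient $\pi$ of $\Omega_u$.}\\

The proof uses the microlocalization $D_A$ of \cite{B2}, here in infinite rank, and a contraction argument in the spirit of Katz' Hodge--Newton decomposition \cite{Ka}. The essential point is that one neighbourhood of the identity works for all steps of the filtration.

It remains to find an irreducible subquotient with $\rk(\pi)=\infty$. In Section \ref{tree} we differentiate with respect to the coordinates of a generic $u$. This shows that a subrepresentation of Gelfand--Kirillov dimension $d$ has few relations along the tree, and we prove that a supersingular representation of that dimension has many. The first of these steps resembles Schofield's study of general representations of quivers \cite{So}. It needs a fact about two-sided ideals in Iwasawa algebras, which we prove in Section \ref{ideals}. Section \ref{end} concludes by a Baire argument.

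\section{Functionals and $(\varphi,\Gamma)$-modules}

From now on $F/\Qp$ is unramified of degree $d\ge2$, and $p\ge5$ and $q=p^d$. Representations are smooth, over a field $k$ containing $\Fb$. Let $G={\rm PGL}_2(F)$ and $K={\rm PGL}_2(\OF)$, with principal congruence subgroups $K_m$. Let $I\supset I_1$ be the upper Iwahori subgroup and its pro-$p$ radical. Put
$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad t=\begin{pmatrix}p&0\\0&1\end{pmatrix},\quad w=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\Pi=\begin{pmatrix}0&1\\p&0\end{pmatrix}.$$
Then $t=w\Pi$ and $\Pi^2=1$. With $J=\langle I,\Pi\rangle$ the action on the tree gives $G=K*_IJ$. Let $N_m=n(p^m\OF)$, let $\overline N_m$ be its transpose, and let $T_m={\rm diag}(1+p^m\OF,1)$ for $m\ge1$.

Let $\Lambda=k[[I_1]]$, with maximal ideal $\m$. By \cite[\S5.3]{B1} the ring $\gr\Lambda$ is generated by elements $y_j,z_j$ of degree one, for $j\in{\mathbb Z}/d$. The elements $h_j=[y_j,z_j]$ are central, the other commutators of generators vanish, and the ordered monomials in the $y_j,z_j,h_j$ form a basis. We choose lifts $Y_j\in k[[N_0]]$, $Z_j\in k[[\overline N_1]]$ and $H_j\in k[[T_1]]$ with $tY_jt^{-1}=Y_{j-1}^p$, see \cite[\S3.1]{B2}.

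Let $\pi$ be admissible. Its dual $M=\pi^\vee$ is finitely generated over $\Lambda$, and we filter it $\m$-adically. We write $\pi[\ell]$ for the subspace of $\pi$ killed by $\m^\ell$. It is $J$-stable and dual to $M/\m^\ell M$. The module $\gr M$ is finite over the central polynomial ring
$${\mathcal R}=\gr k[[K_2]]=k[y_j^{p^2},z_j^p,h_j^p].$$
We regard its support $\Supp\pi$ as a closed subset of the affine space with coordinates $y,z,h$. Its dimension is the Gelfand--Kirillov dimension of $\pi$. Put
$$\rk(\pi)=\dim_{k(y)}\,k(y)\otimes_{k[y]}\gr M .$$

\begin{lem}\label{basic} (a) With $c_0=d(p-1)$ we have $t^{-1}\m^{p\ell+c_0}M\subset\m^\ell M$ and $k[K]\pi[\ell]\subset\pi[p\ell+c_0]$.

(b) If $\pi$ is irreducible then $\Supp\pi$ is equidimensional, of dimension $\delta$ say. If moreover $\rk(\pi)>0$ then $\delta\ge d$, and $\delta>d$ implies $\rk(\pi)=\infty$.
\end{lem}

\pf (a) The ideal $\m^{p\ell+c_0}$ is topologically spanned by monomials $Y^{p\alpha}Z^\beta H^\gamma Y^{\alpha'}$ with all $\alpha'_j<p$ and $p|\alpha|+|\beta|+2|\gamma|\ge p\ell$. For these, $t^{-1}Y^{p\alpha}Z^\beta H^\gamma t\in\m^\ell$. The second claim follows by duality, as $K=I\cup N_0t\Pi I$.

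(b) The largest $k[[K_2]]$-submodule of $M$ of dimension $<\delta$ is $G$-stable, hence zero. So $M$ is pure, and its support is equidimensional by the theorem of Gabber and Kashiwara (see \cite{Bj}). If $\rk(\pi)>0$ then some component dominates ${\rm Spec}\,k[y]$, and its generic fibre has dimension $\delta-d$.\ep

As in \cite[\S3.1]{B2} let $A=k((Y_0))\langle(Y_j/Y_0)^{\pm1}\rangle$ be the completion of $k[[N_0]][1/\prod_jY_j]$ for the order valuation $v$. Let $\KK$ be the completion of its fraction field. Conjugation by $t$ induces a $k$-linear endomorphism $\varphi$ of $A$ and of $\KK$, finite free of degree $q$, with $v\circ\varphi=pv$. Put $D_A(\pi)=A\widehat\otimes_{k[[N_0]]}M$. Its graded module is $(\gr M)[1/\prod_jy_j]$, so $D_A$ is exact. Likewise $\pi\mapsto\KK\widehat\otimes_{k[[N_0]]}M$ is exact, and its value has dimension $\rk(\pi)$ (we do not distinguish between infinite cardinals).\\

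{\bf Definition:} Let $A\to\LL$ be a continuous $k$-algebra homomorphism into a complete valued field, normalized by $v(Y_j)=1$. Let $\chi(x)\in\LL$ be the image of $n(x)$. We let $\DD_\LL(\pi)$ be the space of bounded $A$-linear maps $D_A(\pi)\to\LL$, called {\it functionals}. Equivalently, a functional is a $k$-linear map $\mu:M\to\LL$ with $\mu(n(x)m)=\chi(x)\mu(m)$ and
$$v(\mu):=\inf_{\ell}\,(v(\mu(\m^\ell M))-\ell)>-\infty .$$

The two main cases are $\LL=\KK$, and $\LL=k((X))$ with $\chi(x)=(1+X)^{-\Tr x}$ and $\varphi(X)=X^p$. In the second case all $Y_j$ do have valuation one, because the trace is the sum of all embeddings. Define
$$\Psi:D_A(\pi)\longrightarrow\varphi^*D_A(\pi),\qquad m\mapsto\sum_{x\in\OF/p}n(x)\otimes t^{-1}n(-x)m .$$
This map is $A$-linear, and it is bounded by Lemma \ref{basic}(a). In both main cases its transpose is the $\varphi$-semilinear operator $\Phi$ on $\DD_\LL(\pi)$ given by
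\begin{equation}\label{Phi}
(\Phi\mu)(m)=\sum_{x\in\OF/p}\chi(x)\,\varphi(\mu(t^{-1}n(-x)m)),\qquad v(\Phi\mu)\ge pv(\mu)-c_0-p .
\end{equation}

\begin{lem}\label{sep} Let $A\to\LL$ be as in the definition. Let $\nu:M\to\LL$ be $k$-linear, with $\nu(n(x)m)=\chi(px)\nu(m)$ and $v(\nu(\m^\ell M))\ge p\ell-C$ for some $C$ and all $\ell$. If $\sum_{x\in\OF/p}\chi(x)\nu(t^{-1}n(-x)m)=0$ for all $m$, then $\nu=0$.

In particular, in the two main cases $\Phi$ preserves linear independence.
\end{lem}

\pf We use Teichm\"uller representatives $x$ and put $\nu_x(m)=\nu(t^{-1}n(-x)m)$. For $\gamma={\rm diag}(a,1)\in T_i$ we have $\gamma-1\in\m^{2p^{i-1}}$ and
$$\nu_x(\gamma m)=\chi((a-1)x)\,\nu(\gamma t^{-1}n(-x)m).$$
The factor $\chi((a-1)x)$ is congruent to $1$ modulo valuation $p^i$. It is multiplicative in $a$ modulo valuation $p^{2i}$. For each representative $x'\ne0$ choose $\gamma_{x'}={\rm diag}(a_{x'},1)\in T_i$ such that $c_{x'}=\chi((a_{x'}-1)x')$ satisfies $v(c_{x'}-1)=p^i$. Put $R=\prod_{x'\ne0}(\gamma_{x'}-c_{x'})$, extend $\nu_x$ linearly over $\LL$, and assume $p^i\ge q$.

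Modulo valuation $qp^i-C$, the value $\nu_x(Rm)$ is obtained by applying $\nu$ to
$$\prod_{x'\ne0}\Big(\big(\chi((a_{x'}-1)x)-c_{x'}\big)+\chi((a_{x'}-1)x)(\gamma_{x'}-1)\Big)\,t^{-1}n(-x)m .$$
Expand the product. Each first summand contributes valuation at least $p^i$, and each second summand at least $2p^i$. So modulo valuation $qp^i-C$ only the product of all first summands remains. This product is zero for $x\ne0$, and it has valuation $(q-1)p^i$ for $x=0$. The hypothesis therefore gives $v(\nu(t^{-1}m))\ge p^i-C$ for all large $i$. Hence $\nu=0$.

For the last statement, take $\nu=\sum_ja_j\,\varphi\circ\mu_j$ with $(a_j)$ a basis of $\LL$ over $\varphi(\LL)$.\ep

We recall Breuil's functor \cite{Br}. Let $N'=\{n(x)\,|\,x\in\OF,\ \Tr x=0\}$ and choose $n_0=n(x_0)\in N_0$ with $\Tr x_0=1$. On $\pi^{N'}$ we have the operators $X=n_0-1$ and ${\sf F}=\sum_{n\in N'/tN't^{-1}}nt$, and an action of $\Gamma={\rm diag}({\mathbb Z}_p^\times,1)$. Then
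$$\D(\pi)=\varprojlim_V V^\vee[1/X],$$
where $V$ runs through the $\Gamma$-stable finitely generated $k[[X]][{\sf F}]$-submodules of $\pi^{N'}$ with $\dim_kV[X]<\infty$. The $V^\vee[1/X]$ are finite dimensional \'etale $(\varphi,\Gamma)$-modules over $k((X))$, and the transition maps are surjective.

\begin{lem}\label{breuil} If $S\subset\DD_{k((X))}(\pi)$ is a finite dimensional $\Phi$-stable subspace, then $\dim\D(\pi)\ge\dim S$.
\end{lem}

\pf Write $\mu\in S$ as a Laurent series $\sum_i\mu_iX^i$ with $\mu_i\in\pi$. Then $n(x)\mu=(1+X)^{\Tr x}\mu$, that is, $\mu_i\in\pi^{N'}$ and $(n_0-1)\mu_i=\mu_{i-1}$. So $\mu\mapsto\mu_0$ is $k[[X]]$-linear, and its kernel is the lattice $S^+=S\cap X\pi[[X]]$. Let $V\cong S/S^+$ be its image. Formula (\ref{Phi}) reads
$$(1+X)^{p-1}\Phi\mu=((n_0-1)-X)^{p-1}\sum_i{\sf F}\mu_i\,X^{pi}.$$
Comparing the coefficients of $X^{p-1}$ gives ${\sf F}\mu_0=(\Phi'\mu)_0$ with $\Phi'=(1+X^{-1})^{p-1}\Phi$. So $V$ is ${\sf F}$-stable. By Lemma \ref{sep}, $k[[X]]\Phi'S^+$ contains $X^bS^+$ for some $b$. Hence $V$ is generated over $k[[X]][{\sf F}]$ by $X^{-a}S^+/S^+$ as soon as $(p-1)a>b$. By smoothness $V$ has only finitely many $\Gamma$-translates. Their sum occurs in the limit defining $\D(\pi)$, and its dual has rank at least $\dim S$.\ep

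\section{A Hodge--Newton filtration}

In this section $k=\Fb$ and $p\ge\max\{29,4d+7\}$. The following proposition collects all that we need from global methods.

\begin{pro}\label{base} There is an admissible $G$-representation $\Omega$, injective as a $K$-representation, with the following properties.

(a) $\Omega^\vee$ has a $\Lambda$-basis $f_1,\dots,f_r$ and commuting continuous $G$-endomorphisms $\theta_1,\dots,\theta_{2d}$ with $\theta_if_s\in\m^2\Omega^\vee$. The class of $\theta_if_s$ in $\gr^2\Omega^\vee$ is $\lambda_{is}f_s$, where, for each $s$, the $\lambda_{is}$ form a basis of the span of the $y_jz_j$ and $h_j$.

(b) $\Omega$ has an irreducible supersingular subquotient $\pi_0$ with $0<\rk(\pi_0)<\infty$.
\end{pro}

\pf Put $a=\max\{12,2d+2\}$. Choose a reducible non-split two dimensional mod $p$ representation $\overline\rho$ of ${\rm Gal}(\overline F/F)$ whose only Serre weight $\sigma$ is a twist of $\bigotimes_j({\rm Sym}^a)^{{\rm Fr}^j}$. By \cite[Cor.~A.3]{GeK} an unramified twist of $\overline\rho$ has a globalization as required in \cite{HW} and \cite{B4}. Let $\pi(\overline\rho)$ be the Hecke eigenspace of minimal level, and let $M_\infty$ be the minimal patched module with fixed central character, reduced modulo the uniformizer. It is a module over a complete local ring $(R_\infty,\m_\infty)$, with a commuting action of ${\rm GL}_2(F)$. We use the following known facts.

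(i) $M_\infty/\m_\infty=\pi(\overline\rho)^\vee$. The functor $W\mapsto M_\infty(W)=\Hom_{{\rm GL}_2(\OF)}(W,M_\infty^\vee)^\vee$ is exact on finite dimensional representations with the given central character. It kills all Serre weights other than $\sigma$, and $M_\infty(\sigma)$ is isomorphic to a formally smooth quotient of $R_\infty$. See \cite[\S8]{HW} and \cite{EGS}.

(ii) A character of the Iwahori subgroup which occurs in $\pi(\overline\rho)[1]$ occurs exactly once in $\pi(\overline\rho)[3]$, see \cite[Theorem 1.3]{HW}.

(iii) $\pi(\overline\rho)$ lies in $\mathcal C$ and has finite length. Two of its constituents are principal series and the others are supersingular \cite[\S1.1]{B4}. We have $\dim\D(\pi(\overline\rho))=2^d$ by \cite{Wa}, see \cite[\S1.2]{B4}.

(iv) On $\mathcal C$ the functor $\D$ is exact, $D_A$ is finite projective over $A$, and $\D$ is a quotient of $k((X))\otimes_AD_A$, see \cite[\S3.1]{B2}.

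Let $\underline x$ be a sequence in $\m_\infty$ lifting a regular system of parameters of $M_\infty(\sigma)$. It is regular on each nonzero $M_\infty(W)$, so $W\mapsto M_\infty(W)/\underline x$ is exact. Therefore $(M_\infty/\underline x)^\vee$ restricts to an injective envelope of $\sigma$. (This base change is also used in \cite{HW}.) Extend scalars to $k$. As $a$ is even we may twist so that the central character becomes trivial. The result is $\Omega$. It contains the corresponding twist of $\pi(\overline\rho)$. Since $\D$ has dimension one on principal series and $2^d>2$, assertion (b) follows from (iii) and (iv).

Choose the $f_s$ to be eigenvectors for the finite diagonal torus, and let $\alpha$ be the root. By the structure of injective envelopes for ${\rm GL}_2({\mathbb F}_q)$, see \cite[\S3]{BP}, the characters of $f_s$ and $f_{s'}$ for $s\ne s'$ differ by $\alpha^{(p-1-a)\sum\epsilon_jp^j}$, with $\epsilon_j\in\{0,\pm1\}$ not all zero. As $3\le p-1-a\le p-4$, this is not the character of a monomial of degree $\le2$ in $\gr\Lambda$. The only such monomials with trivial character are $1$, the $y_jz_j$ and the $h_j$. So each $\theta\in\m_\infty$ sends $f_s$ to $\lambda f_s$ modulo $\m^3\Omega^\vee$, with $\lambda$ in the span of the $y_jz_j$ and $h_j$. By (ii) these $\lambda$ span that whole space, for each $s$. Take for the $\theta_i$ general $k$-linear combinations of elements of $\m_\infty$.\ep

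{\bf Definition:} For $u\in{\rm Aut}_I(\Omega)$ let $\Omega_u$ be the representation of $G=K*_IJ$ which equals $\Omega$ as a $K$-representation and on which $\Pi$ acts by $\Pi_u=u\Pi u^{-1}$. We say that $u$ has {\it level} $e$ if it is the identity on $\Omega[e]$.

\begin{satz}\label{HN} There is an $e_0$ such that, for each $u$ of level $e_0$ and each subquotient $\pi$ of $\Omega_u$, we have $\dim\D(\pi)\ge\rk(\pi)$.
\end{satz}

\pf The Banach module $\M=D_A(\Omega_u)$ does not depend on $u$. For a matrix, $v$ denotes the infimum of the valuations of its entries, and $\varphi$ is applied entrywise.

{\it Step 1: The matrix of $\Psi$.} Put $\tau_i=\theta_i/Y_0^2$. The ring $(\gr\Lambda)[1/\prod y_j]$ is a free left $\gr A$-module on the monomials in the commuting elements $y_jz_j$ and $h_j$. By Proposition \ref{base}(a) the elements $\tau^\alpha f_s$, for $\alpha\in{\mathbb Z}_{\ge0}^{2d}$, therefore form an orthonormal basis of $\M$. Thus $\M=A\langle\tau\rangle^r$ and $\varphi^*\M=A\langle\tau'\rangle^r$, where $\tau'_i=\theta_i/\varphi(Y_0)^2$.

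For $u=1$ the map $\Psi$ commutes with the $\theta_i$. Its matrix is then $P\Delta$, where $\Delta$ is diagonal with entry $(\varphi(Y_0)/Y_0)^{2|\alpha|}$ at $(\alpha,s)$, and where $P$ is multiplication by a matrix in $M_r(A\langle\tau'\rangle)$. The entry of $\Delta$ has valuation $(2p-2)|\alpha|$, and $v(P)\ge0$.

We claim that $P$ is invertible. Otherwise $\det P$ lies in a maximal ideal of the affinoid algebra $A\langle\tau'\rangle$, with residue field $\LL$ say. We obtain a nonzero bounded $A\langle\tau'\rangle$-linear map $\varphi^*\M\to\LL$ which kills the image of $\Psi$. Its composite with $m\mapsto1\otimes m$ is nonzero on some $f_s$, and this contradicts Lemma \ref{sep}. Choose an integer $c\ge0$ with $v(P^{-1})\ge-c$ and put $e_0=c+1$.

Now let $u$ have level $e_0$. On $\Omega_u^\vee$ the element $t^{-1}=\Pi w$ acts by $(1+E)t^{-1}$, where $1+E=\Pi_u\Pi$ is $\Lambda$-linear and $E(\Omega^\vee)\subset\m^{e_0}\Omega^\vee$. So the matrix of $\Psi$ for $\Omega_u$ is $Q\Delta$, with $Q=(1+\varphi(E))P$ and $v(Q-P)\ge pe_0$.

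{\it Step 2: The filtration.} Fix $n\ge0$. Write $\M=\M_\le\oplus\M_>$ according to $|\alpha|\le n$ or $|\alpha|>n$, and similarly for $\varphi^*\M$. The operators $P$ and $P^{-1}$ preserve the second summand. So the first diagonal block $P_\le$ of $P$ is invertible, with $v(P_\le^{-1})\ge-c$. For a bounded map $g:\M_>\to\M_\le$ with $v(g)\ge e_0$ define a block row by
$$(B,C)=(1,-\varphi(g))\,Q .$$
Then $v(B-P_\le)\ge pe_0>c$ and $v(C)\ge pe_0$. Hence $B$ is invertible with $v(B^{-1})\ge-c$, and $v(B^{-1}C)\ge pe_0-c>e_0$. Consider the map
\begin{equation}\label{fix}
g\longmapsto-\Delta_\le^{-1}B^{-1}C\Delta_> .
\end{equation}
We have $v(\Delta_\le^{-1})+v(\Delta_>)=2p-2>0$, whatever $n$ is. So (\ref{fix}) preserves the condition $v(g)\ge e_0$, and it turns a difference of valuation $b\ge e_0$ into one of valuation at least $pb-c>b$. Let $g$ be its fixed point. Put $\M_n=\ker(1,-g)\subset\M$. The fixed point equation says that $\Psi(\M_n)\subset\varphi^*\M_n$. The quotient $\M/\M_n$ is finite free over $A$.

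{\it Step 3: Attraction.} We identify $\DD=\DD_\KK(\Omega_u)$ with the space of bounded row vectors $\mu=(\mu_\le,\mu_>)$. Then $\Phi\mu=\varphi(\mu)Q\Delta$. The annihilator $S_n\subset\DD$ of $\M_n$ is finite dimensional, and it is the kernel of $\epsilon_n(\mu)=\mu_>+\mu_\le g$. Call a finite dimensional subspace $S\subset\DD$ {\it $b$-close} if $v(\epsilon_n(\mu))\ge v(\mu)+b$ for all $\mu\in S$.

{\it Claim: If $S$ is $b$-close with $b\ge e_0$, then $\KK\Phi(S)$ is $(pb-c)$-close.}

The map $\varphi$ takes an orthonormal basis of $S$ to an orthonormal family. So each nonzero $\sigma\in\KK\varphi(S)$ has the form $\sigma=\sigma_\le(1,-\varphi(g))+\eta$ with $v(\eta)\ge v(\sigma)+pb$. It follows that $v(\sigma_\le)=v(\sigma)$ and $\sigma Q=\sigma_\le(B,C)+\eta Q$. Thus $v((\sigma Q)_\le)\le v(\sigma)+c$, and $\mu=\sigma Q\Delta$ satisfies $v(\mu)\le v(\sigma)+c+(2p-2)n$. On the other hand
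$$\epsilon_n(\mu)=\big((\eta Q)_>-(\eta Q)_\le B^{-1}C\big)\Delta_>$$
has valuation at least $v(\sigma)+pb+(2p-2)(n+1)$. This proves the claim.

Let $\DD'\subset\DD$ be a closed $\Phi$-stable subspace containing an $e_0$-close subspace $S$. By the claim and Lemma \ref{sep}, $\DD'$ contains $b$-close subspaces of dimension $\dim S$ for arbitrarily large $b$. So $S_n$ has subspaces of that dimension on which $S_n\to\DD/\DD'$ has arbitrarily small norm. On a fixed complement of its kernel this map is bounded below. Therefore
\begin{equation}\label{attr}
\dim(S_n\cap\DD')\ge\dim S .
\end{equation}

{\it Step 4: Subquotients.} Write $\pi=\pi'/\pi''$ with $\pi''\subset\pi'\subset\Omega_u$. Put $\DD'=\DD_\KK(\pi')$ and $\DD''=\DD_\KK(\pi'')$. These are closed $\Phi$-stable subspaces of $\DD$. Exactness and the Hahn--Banach theorem give $\DD'/\DD''=\DD_\KK(\pi)$. Let $s\le\rk(\pi)$ be an integer. Choose $S^0\subset\DD'$ of dimension $s$ with $S^0\cap\DD''=0$. By Lemma \ref{sep} for $\pi$, the space $S^1=\KK\Phi(S^0)$ has the same two properties.

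Each $\mu\in S^1$ is of the form $\mu'\Delta$ with $\mu'$ bounded. By (\ref{fix}) we get $v(\epsilon_n(\mu))\ge v(\mu)+(2p-2)n-C_1$. Since $\DD''$ is closed, we also have $v(\mu+\mu'')\le v(\mu)+C_2$ for $\mu\in S^1$ and $\mu''\in\DD''$. The constants $C_1,C_2$ do not depend on $n$. So $S^1\oplus(S_n\cap\DD'')$ is $e_0$-close for large $n$, and (\ref{attr}) gives
$$\dim(S_n\cap\DD')-\dim(S_n\cap\DD'')\ge s .$$
Let $\M'\subset\M''$ be the kernels of the maps from $\M$ to $D_A(\pi')$ and $D_A(\pi'')$. The left hand side is the generic rank of
$${\mathcal N}=(\M''+\M_n)/(\M'+\M_n).$$
This is a finitely generated $A$-module and a continuous quotient of $D_A(\pi)=\M''/\M'$. As $\varphi$ is flat, $\Psi$ descends to it. Every fibre of $\mathcal N$ has dimension at least $s$. So $\Hom_A({\mathcal N},k((X)))$ is a finite dimensional $\Phi$-stable subspace of $\DD_{k((X))}(\pi)$ of dimension at least $s$. Now apply Lemma \ref{breuil}.\ep

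\section{Two-sided ideals}\label{ideals}

Here $k\supset\Fb$ is arbitrary, and $G_0$ is one of the groups $K$, $J$. For torsion free open subgroups of ${\rm SL}_2({\mathbb Z}_p)$ the next statement is due to Ardakov, Wei and Zhang \cite{AWZ}. We need it over $\OF$ and include a proof. The idea of recovering multiplication by functions from conjugation by deep group elements is close to Ardakov's use of Mahler expansions in \cite{Ar}.

\begin{pro}\label{twosided} Each nonzero two-sided ideal of $k[[G_0]]$ has finite codimension.
\end{pro}

\pf Let $L\subset{\mathfrak{sl}}_2(F)$ be a small $G_0$-stable $\OF$-lattice, so that $U=\exp L$ is a uniform normal subgroup of $G_0$. Put $U_n=\exp(p^nL)$. We first treat a proper nonzero ideal $\mathfrak a$ of $k[[U]]$. We view its elements as measures on $U$.

Let ${\mathcal S}=k[[L]]$, a commutative power series ring with maximal ideal $\mathfrak n$. The isomorphism $L/p^nL\cong U_n/U_{2n}$ gives a $U$-equivariant homomorphism from $\mathcal S$ to the local ring $R_n=k[U/U_{2n}]/{\mathfrak a}$. We regard $R_n$ as a left $\mathcal S$-module. Consider the valuations $v:{\mathcal S}\to[0,\infty]$ with $v({\mathfrak n})=1$. They form a compact space under pointwise convergence. Each $v$ defines a homomorphism $\chi_v$ from $\mathcal S$ to a complete valued field. Put $U_v=\{g\in U\,|\,\chi_v\circ g=\chi_v\}$.

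{\it Claim 1: Suppose that $\lambda(U')\ne0$ for some $\lambda\in\mathfrak a$ and some open subgroup $U'\supset U_v$. Then there are $b\in\mathfrak n$ and an $\mathfrak n$-primary ideal $\mathfrak e$ with $v(b)<v({\mathfrak e})$ and $bR_n\subset{\mathfrak e}R_n$ for all $n$.}

For a continuous function $f:U\to\mathcal S$ put $\langle f\rangle=\int f(g)g\,d\lambda(g)\in R_n$. This is $\mathcal S$-linear in $f$. If $f(g)=g(a)$ with $a\in\mathcal S$, then $\langle f\rangle=\lambda a=0$. The $\mathcal S$-span of these functions is an algebra, and after applying $\chi_v$ it separates the points of $U_v\backslash U$. By the non-archimedean Stone--Weierstrass theorem, and after clearing denominators, it contains an $f$ such that
$$v(b\,1_{U'}(g)-f(g))>v(b)\qquad\mbox{for all }g\in U,$$
for some $b\in\mathfrak n$ with $v(b)<\infty$. Let $\mathfrak e$ be generated by these differences and a high power of $\mathfrak n$. Then $b\langle1_{U'}\rangle\in{\mathfrak e}R_n$. The element $\langle1_{U'}\rangle$ has augmentation $\lambda(U')\ne0$, so it is a unit. This proves Claim 1.

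{\it Claim 2: The hypothesis of Claim 1 holds for every $v$.}

It holds if $U_v=1$, since $\mathfrak a$ is nonzero and stable under translations. In general, the kernel of the character $\chi_v|_L$ is a proper saturated sublattice of $L$. So it is orthogonal to some nonzero $\xi\in{\mathfrak{sl}}_2(F)$ for the trace form over $\Qp$. It contains $({\rm Ad}\,g-1)L$ for each $g\in U_v$. Hence $U_v$ lies in the centralizer $Z=\exp(L\cap F\xi)$ of $\xi$.

Assume that $\lambda(ZU_i)=0$ for all $\lambda\in\mathfrak a$ and all $i$. Then $\mathfrak a$ kills $k[U/ZU_{2n}]$, which thus is an $R_n$-module. As an $\mathcal S$-module it has the direct summand $k[L/(p^nL+L\cap F\xi)]$. Let $v'$ be the order valuation of the quotient ${\mathcal S}'=k[[L/L\cap F\xi]]$ of $\mathcal S$. We have $U_{v'}=1$, because ${\rm Ad}\,g-1$ has rank two for $1\ne g\in U$. Take $b$ and $\mathfrak e$ as in Claim 1 for $v'$. Passing to the above summands for all $n$ gives $b\in{\mathfrak e}{\mathcal S}'$. This contradicts $v'(b)<v'({\mathfrak e})$ and proves Claim 2.

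By compactness there are finitely many pairs $(b_i,{\mathfrak e}_i)$ with $b_iR_n\subset{\mathfrak e}_iR_n$ for all $n$, such that each $v$ satisfies $v(b_i)<v({\mathfrak e}_i)$ for some $i$. Put ${\mathfrak d}=\prod_i(b_i,{\mathfrak e}_i)$ and ${\mathfrak e}=\prod_i{\mathfrak e}_i$. Then ${\mathfrak d}R_n={\mathfrak e}R_n$, and $v({\mathfrak d})<v({\mathfrak e})$ for all $v$. Applying this to the Rees valuations of $\mathfrak d$ gives ${\mathfrak e}^a\subset{\mathfrak d}^{a+1}$ for large $a$. So ${\mathfrak d}^aR_n=0$ for all $n$. Hence there is an $i$ such that $U_{n+i}$ maps to $1$ in $R_n$ for all $n$. Take $n>i$, and let $\mathfrak b$ be the ideal of $k[[U]]$ generated by $U_{n+i}-1$. We get ${\mathfrak b}\subset{\mathfrak a}+{\mathfrak b}^p$. By Nakayama's lemma ${\mathfrak b}\subset\mathfrak a$, so $\mathfrak a$ has finite codimension.

It remains to see that a nonzero ideal of $k[[G_0]]$ meets $k[[U]]$. Let $D$ be the skew field of fractions of $k[[U]]$. It suffices that the crossed product $D*(G_0/U)$ is simple. For this it suffices that any $a\in Dg$ with $g\in G_0-U$ which commutes with $U$ is zero. The elements of $k[[U]]$ which multiply $a$ into $k[[U]]g$ form a nonzero two-sided ideal, hence one of finite codimension. As ${\rm Ext}^1_{k[[U]]}(k,k[[U]])=0$ we get $a\in k[[U]]g$. So $a$ is a conjugation invariant measure on $Ug$. All orbits of the pro-$p$ group $U$ on $Ug$ are infinite, and therefore $a=0$.\ep

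\begin{kor}\label{rank} Let $\Omega\to\overline\Omega$ be a nonzero map of admissible $G_0$-representations, with $\Omega$ injective. There are $\varepsilon>0$ and an open normal subgroup $U'$ of $G_0$ such that, for each finite dimensional $G_0$-representation $W$, the map $\Hom_{G_0}(W,\Omega)\to\Hom_{G_0}(W,\overline\Omega)$ has rank at least $\varepsilon\dim(W/W^{U'})$.
\end{kor}

\pf Choose $m\ne0$ in the image of $\overline\Omega^\vee\to\Omega^\vee$, and a $k[[G_0]]$-linear map $\Omega^\vee\to k[[G_0]]$ sending $m$ to some $\lambda\ne0$. Composing it with all maps $k[[G_0]]\to W^\vee$ shows that the rank is at least $\dim\lambda W^\vee$. By Proposition \ref{twosided} the two-sided ideal generated by $\lambda$ contains $U'-1$ for some $U'$. Let $g_1,\dots,g_n$ generate $U'$ topologically. Each $g_i-1$ is a sum of at most $C$ terms $a\lambda a'$, for some $C$. Thus $\dim(W/W^{U'})\le nC\dim\lambda W^\vee$.\ep

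\section{Relations along the tree}\label{tree}

Again $k\supset\Fb$ is arbitrary. Put $G_s=K$ for even $s$ and $G_s=J$ for odd $s$.\\

{\bf Definition:} Let $\pi$ be admissible and let $V\subset\pi$ be a finite dimensional $J$-stable subspace. Put $V_0=V$ and $V_{s+1}=k[G_s]V_s$. For $s\ge1$ the space $V_{s-1}$ is $G_s$-stable, and we define the $G_s$-representation
$$W_s(V)=\ker\big(\Ind_I^{G_s}(V_s/V_{s-1})\longrightarrow V_{s+1}/V_{s-1}\big).$$
We say that $\pi$ has {\it few relations} if $\dim\pi[\ell]=O(\ell^d)$ and if there is a constant $C$ such that for every $S$
$$\limsup_{\ell\to\infty}\ \ell^{-d}\sum_{s\le S}\dim W_s(\pi[\ell])\le C .$$

We will twice use the following remark. If $\dim\pi[\ell]=O(\ell^d)$ then $\dim\gr^\ell\pi^\vee=O(\ell^{d-1})$. Moreover, by prime avoidance there is a homogeneous $\xi\in\mathcal R$ of positive degree such that the $\xi$-power torsion of $\gr\pi^\vee$ is finite dimensional.

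\subsection{Generic gluings}

Let $\Omega$ be as in Proposition \ref{base}, let $\Omega''$ be a proper subrepresentation, and put $\Theta=\Omega/\Omega''$. For $e\ge1$ let $\E_e$ be the space of $I$-endomorphisms of $\Omega$ which kill $\Omega''+\Omega[e]$. Then $1+\E_e$ is a group of automorphisms of level $e$. For $u$ in it, $\Omega''$ is a subrepresentation of $\Omega_u$, and we put $\Theta_u=\Omega_u/\Omega''$. The same definitions apply after extension of scalars.

The space $\E_e$ is linearly compact. Choose a topological basis $E_1,E_2,\dots$; each vector of $\Omega$ is killed by almost all $E_i$. For $u_1\in1+\E_1$, the {\it generic point} of the coset $(1+\E_e)u_1$ is the automorphism
$$u=(1+\textstyle\sum_ix_iE_i)\,u_1\qquad\mbox{over}\quad k=\Fb(x_1,x_2,\dots),$$
where the $x_i$ are independent variables.

\begin{pro}\label{generic} Let $u$ be such a generic point. Each subrepresentation $\pi\subset\Theta_u$ with $\dim\pi[\ell]=O(\ell^d)$ has few relations.
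\end{pro}

\pf We work over $k$. The module $\Theta^\vee$ is nonzero and torsion free, so it has dimension $3d$, and $\pi\ne\Theta_u$.

Let $E\in\E_e$. Write $E(1+\sum x_iE_i)=\sum c_iE_i$, and let $\partial$ be the derivation of $k/\Fb$ with $\partial x_i=c_i$. It acts on $\Omega\otimes k$ through the second factor, and $\partial u-u\partial=Eu$. So $\partial$ commutes with $K$, while $\partial-E=u\partial u^{-1}$ commutes with the action of $J$ on $\Omega_u$. By the Leibniz rule these operators induce $k$-{\it linear} maps
$$a_K,\ a_J:\ \pi\longrightarrow\Theta_u/\pi .$$
They are equivariant for $K$ and $J$ respectively, and they depend linearly on $E$. Their difference is the map $\overline E$ induced by $E$.

Let $V=\pi[\ell]$ with $\ell\ge e$. For $s\ge1$ let $\E(s)\subset\E_e$ be the subspace of those $E$ which, viewed as maps $\Theta\to\Omega$, kill $V_{s-1}$. Let $\E'\subset\E(1)$ be the subspace where $a_K|_V=0$. Its codimension is at most
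$$\dim\Hom_I(V,\Theta_u/\pi)\le\dim(\Theta_u/\pi)^{I_1}\cdot\dim V\le C'\ell^d .$$
Let $E\in\E'\cap\E(s)$. The maps $a_K$ and $a_J$ agree on $V_{s-1}$ and vanish on $V_0$. By induction both vanish on $V_{s-1}$, and $a_{G_{s-1}}$ vanishes on $V_s$. So $\overline E=\pm a_{G_s}$ on $V_s$. The $G_s$-map $\Ind_I^{G_s}(V_s/V_{s-1})\to\Theta_u/\pi$ induced by $\overline E$ therefore kills $W_s=W_s(V)$.

The representation $\Omega_u$ is injective over $I$, $K$ and $J$, and $V$ contains the intersection of $\pi$ with the image of $\Omega[e]$. So the maps
$$\E(s)/\E(s+1)\longrightarrow\Hom_I(V_s/V_{s-1},\Omega_u)\longrightarrow\Hom_{G_s}(W_s,\Omega_u)$$
are surjective. We have just seen that the image of $\E'\cap\E(s)$ dies in $\Hom_{G_s}(W_s,\Theta_u/\pi)$. Summing over $s$ and applying Corollary \ref{rank} to $\Omega_u\to\Theta_u/\pi$, for $K$ and for $J$, we obtain
$$\varepsilon\sum_s\dim(W_s/W_s^{U'})\le C'\ell^d .$$
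Here $\varepsilon$ and the open subgroup $U'$ do not depend on $\ell$ or $s$.

It remains to show that $\dim W_s^{U'}=O(\ell^{d-1})$ for fixed $s$. Since $W_s\subset\Ind_I^{G_s}(\pi/V_{s-1})$, this dimension is at most a constant times $\dim(\pi/V_{s-1})^{I_1}$. The latter is the minimal number of generators of the annihilator of $V_{s-1}$ in $\pi^\vee$. Let $M'\subset\gr\pi^\vee$ be the graded module of that annihilator. By Lemma \ref{basic}(a) it contains everything of degree $\ge\ell'$ for some $\ell'=O(\ell)$, so it is generated in degrees $\le\ell'$. Its number of generators is thus at most $\dim(M'/\xi M')_{\le\ell'}$. Up to a constant, this is at most the dimension of the top $\deg\xi$ graded pieces of $(\gr\pi^\vee)_{\le\ell'}$, which is $O(\ell^{d-1})$.\ep

\subsection{Supersingular representations have many relations}

Let $\Sigma$ be the union of the two linear spaces $\{z=h=0\}$ and $\{y=h=0\}$. It is the support of a principal series representation.

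\begin{pro}\label{planes} If $\pi$ has few relations, then each $d$-dimensional component of $\Supp\pi$ lies in $\Sigma$.
\end{pro}

\pf Write $B_s(V)=V_{2s}$. We have $B_s(B_{s'}(V))=B_{s+s'}(V)$ and
\begin{equation}\label{ball}
B_s(V)=\sum_{i\le s}\big(k[N_0]t^iV+\Pi\,k[N_0]t^iV\big).
\end{equation}

{\it Step 1: Choice of scales.} Put $l_s=\dim V_s/V_{s-1}$ and $w_s=\dim W_s(V)$. Then $l_{s+1}=l_s-w_s$ for odd $s$, and $l_{s+1}=ql_s-w_s$ for even $s$. For $a_s=\dim B_s(V)$ this gives
$$(a_{s+2}-qa_{s+1})-(a_{s+1}-qa_s)=-qw_{2s+1}-2w_{2s+2}-w_{2s+3}.$$
Put $\beta(n,s)=q^{-n-s}\dim B_s(\pi[p^n])$. It is bounded in $n$ for each $s$. By hypothesis there is a constant $C_1$ with
$$\limsup_n|\beta(n,s)-\beta(n,s')|\le C_1q^{-s}\qquad\mbox{for all }s'\ge s .$$
The accumulation points, for $n\to\infty$, of the sequences $(\beta(n,s))_s$ form a compact set. The limit over $s$ is a continuous function on this set. Let $\gamma$ be its maximum, attained along $n_1<n_2<\dots$.

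We now consider families $\B$ of finite dimensional spaces indexed by pairs $(j,i)$. We put $m=n_i+j$ and
$$|\B|=\lim_j\lim_i\ q^{-m}\dim\B ,$$
both limits being taken along a fixed non-principal ultrafilter. A family is {\it negligible} if $|\B|=0$. Define
$$\B_s=B_s(\pi[p^m])\quad(s\ge0),\qquad\quad\B'_s=B_{s+j}(\pi[p^{n_i}])\quad(s\in{\mathbb Z}).$$
Then $|\B'_s|=\gamma q^s$. The maximality of $\gamma$ gives $|\B_s|\le\gamma q^s+C_1$. By Lemma \ref{basic}(a) we have $\B'_0\subset\pi[p^m+c_j]$ with $c_j$ independent of $i$. So $\B'_s\subset\B_s$ up to a negligible family, for each $s\ge0$.

{\it Step 2: The small scale generates the large one.} For a family $\B$ of subspaces of $\pi$ put
$$\delta(\B)=\lim_{S\to\infty}|(\B+\B'_S)/\B'_S| .$$
This function is monotone, subadditive and invariant under each fixed $g\in G$. Step 1 shows that $\delta_\infty=\sup_s\delta(\B_s)\le C_1$. We claim that $\delta(\B_0)=0$.

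Fix $x\in\OF$. For $a\in\mathbb Z$ consider the family of operators $X_a=n(p^{m+a}x)-1$, and put $\rho_a=\sup_s\delta(X_a\B_s)$. We have $tX_at^{-1}=X_{a+1}$ and $t^{\pm1}\B_s\subset\B_{s+1}$, so $\rho_a$ does not depend on $a$. For $a\ge1$ the operator $X_a$ kills $\B_{a-1}\subset\pi[p^{m+a}]$, and it preserves each $\B'_S$. Hence $\rho_a\le\delta_\infty-\delta(\B_{a-1})$. This tends to zero, so $\rho_a=0$ for all $a\in\mathbb Z$.

The group $K_{m+a}$ is topologically generated by $3d$ elements $g\,n(p^{m+a}x)g^{-1}$ with fixed $g\in K$ and $x\in\OF$. So $\delta(\B_0)$ is at most the normalized dimension of the $K_{m+a}$-coinvariants of $\B_0$. These are dual to the $K_{m+a}$-invariants of $\pi^\vee/\m^{p^m}\pi^\vee$. The augmentation ideal of $K_{m+a}$ contains an element with symbol $\xi^{p^{m+a-2}}$. So, apart from a space of bounded dimension, the invariants have symbols of degree at least $p^m-p^{m+a-2}\deg\xi$. Their normalized dimension is $O(p^a)$. Letting $a\to-\infty$ proves the claim.

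{\it Step 3: Decomposition along the boundary.} Fix $S\ge0$, put $a=S+2$, and let $b$ be large. Put $V=\B'_{S-a-b}$ and $V^+=\sum_{i\le b}k[N_0]t^iV$. The space $V^+$ is $I$-stable. The family $W_1(V)$ is one of the $W_s(\pi[p^{n_i}])$, so it is negligible. From $|B_1(V)|=q|V|$ we get $|k[K]V/V|=\frac{q-1}2|V|$. Since $k[K]V=V+k[N_0]tV$, it follows that
$$|V^+|\le|V|+(1+q+\dots+q^{b-1})\,\tfrac{q-1}2\,|V|=\tfrac{q^b+1}2\,|V| .$$
Consider the summation map
$$\psi:\ {\mathcal P}=\bigoplus_{x\in\OF/p^a}\big(n(x)t^aV^+\oplus\Pi\,n(x)t^aV^+\big)\longrightarrow\B'_S .$$
We have $|{\mathcal P}|\le\gamma q^S(1+q^{-b})$. By (\ref{ball}) the image of $\psi$ together with $\B'_{S-b}$ spans $\B'_S$. So the kernel and the cokernel of $\psi$ have normalized dimension at most $2\gamma q^{S-b}$.

Let $U_{(m)}$ be the closed subgroup generated by $N_m$ and $\overline N_{m+1}=\Pi N_m\Pi$. It has $2d$ topological generators, it fixes $\B_0$ pointwise, and it preserves each summand of $\mathcal P$. The image of ${\mathcal P}^{U_{(m)}}$ in $({\rm im}\,\psi)^{U_{(m)}}$ has codimension at most $2d\dim\ker\psi$.

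Now $V^+\subset\B'_{-2}\subset\pi[p^{m-1}]$ is fixed by $K_m$. So $t^aV^+$ is fixed by $T_m$ and $\overline N_m$, and its $N_m$-invariants are fixed by $K_m$. As $N_0$ normalizes $N_m$ and $K_m$, we find $\psi({\mathcal P}^{U_{(m)}})\subset\pi^{K_m}+\Pi\pi^{K_m}$. Let first $b$ and then $S$ tend to infinity. By Step 2,
$$\pi[p^m]\subset\pi^{K_m}+\Pi\pi^{K_m}\qquad\mbox{up to a negligible family.}$$

The elements $H_\iota^{p^{m-1}}$ and $Y_\iota^{p^{m-1}}Z_{\iota'}^{p^{m-1}}$ lie in the ideal of $\Lambda$ generated by $K_m-1$, and also in its $\Pi$-conjugate. So they have negligible rank on $\pi^\vee/\m^{p^m}\pi^\vee$. Their degree is $2p^{m-1}$. If $h_\iota$ or $y_\iota z_{\iota'}$ did not vanish on a $d$-dimensional component with prime ideal $\mathfrak p$, then the submodule ${\mathcal R}/{\mathfrak p}$ of $\gr\pi^\vee$ would make this rank at least a positive multiple of $q^m$. So all $h_\iota$ and $y_\iota z_{\iota'}$ vanish on each such component.\ep

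The next argument is a version of Hartshorne's connectedness theorem. For related statements see \cite[\S2.3]{B5} and Hu's appendix to \cite{Zh}.

\begin{pro}\label{ss} Let $k$ be algebraically closed and let $\pi$ be irreducible, admissible and supersingular. Then $\Supp\pi\not\subset\Sigma$.
\end{pro}

\pf Assume the contrary and put $M=\pi^\vee$. Let $M_j$ be the microlocalization of $M$ at the powers of $y_j$, see \cite{LO}. This is an exact functor, and $\gr M_j=(\gr M)[1/y_j]$. Let $M^0$ and $M^+$ be the kernel and the image of $M\to\bigoplus_jM_j$.

The microlocalizations of $M^0$ vanish. So $M^0$ is supported on $\{y=h=0\}$, and it is finitely generated over $k[[\overline N_1]]$. Give $M^+$ the filtration induced from $\bigoplus_jM_j$. By assumption the $k[y]$-module $\gr M$ defines a coherent sheaf $\mathcal F$ on ${\rm Proj}\,k[y]$, and $\gr M^+$ embeds into $\bigoplus_{i\ge0}H^0({\mathcal F}(i))$. This module is finitely generated over $k[y]$, and it is killed by powers of the $z_j$ and $h_j$. So the filtration is good, and $M^+$ is supported on $\{z=h=0\}$.

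Let $M^-\supset M^0$ be the largest $k[[I]]$-submodule of $M$ which is finitely generated over $k[[\overline N_1]]$. The $I$-span of $t^{-1}M^-$ is $\sum_{\overline n\in\overline N_1/\overline N_2}\overline nt^{-1}M^-$, which is again finitely generated over $k[[\overline N_1]]$. Hence $t^{-1}M^-\subset M^-$. The quotient $M/(M^-+\Pi M^-)$ is supported at the origin, so it is finite dimensional. Also $M^-\ne M$. For otherwise $\pi^{\overline N_1}$ would be finite dimensional, hence stable under $t^{\pm1}$, hence fixed by the whole lower unipotent group and so by ${\rm SL}_2(F)$.

Thus the annihilator $\pi^+\subset\pi$ of $M^-$ is nonzero and stable under $I$ and $t$, and $\pi^+\cap\Pi\pi^+$ is finite dimensional. The union $\bigcup_it^{-i}\pi^+$ is stable under the Borel subgroup, on which $\pi$ is irreducible by \cite{Pa2}. So this union is $\pi$. Let $\sigma\subset\pi$ be a Serre weight and put $I^+=\sum_{i\ge0}k[N_0]t^i\sigma$. Then $(I^++\pi^+)/\pi^+$ is finite dimensional, and therefore so is $I^+\cap\Pi I^+$. By Hu's theorem on the canonical diagram \cite{Hu} this means that $\pi$ is of finite presentation. Since $F\ne\Qp$, this contradicts \cite{Wu}.\ep

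\section{The irreducible representations}\label{end}

\begin{satz}\label{main} Let $F/\Qp$ be unramified of degree $d\ge2$, and let $p\ge\max\{29,4d+7\}$. There is an irreducible admissible supersingular representation $\pi$ of ${\rm PGL}_2(F)$ over $\Fb$ with $\dim\D(\pi)=\infty$.

Given $n\ge1$, one can choose $\pi$ together with a $K$-equivariant injection $\pi_0^{K_{n+1}}\to\pi$ which commutes with $\Pi$ on $\pi_0^{K_n}$. Here $\pi_0$ is as in Proposition \ref{base}.
\end{satz}

\pf Write $\pi_0=\Omega_1/\Omega_2$ with $\Omega_2\subset\Omega_1\subset\Omega$. Let $\Omega''\subset\Omega$ be maximal with $\Omega''\cap\Omega_1=\Omega_2$. Then each nonzero subrepresentation of $\Theta=\Omega/\Omega''$ contains $\pi_0$. This remains true over any extension field $k$. Indeed, we may assume that $k$ is algebraically closed. The socle of $\Theta\otimes k$ is then stable under ${\rm Aut}(k/\Fb)$, so it descends to a subrepresentation of $\Theta$. In this subrepresentation $\pi_0$ is a direct summand, so it equals $\pi_0$.

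{\it Step 1: Irreducibility.} Choose a Serre weight $\sigma_0\subset\pi_0$ whose embedding is killed by the spherical Hecke operator, and a vector $0\ne v_0\in\sigma_0^{I_1}$. For $R\ge0$ consider the points $[v']$ of the scheme ${\mathbb P}(\Theta^{I_1})$ for which $v_0$ lies in the span of the $gv'$, where $g$ is a product of at most $R$ elements of $K\cup J$. These sets are constructible and increasing, and they cover the scheme. So one of them is the whole scheme.

For $u\in1+\E_e$ the operators $\Pi_u$ and $\Pi$ agree on any given finite dimensional subspace of $\Theta$, once $e$ is large. Hence, for large $e$ and for each $u\in1+\E_e$ over any extension field, every nonzero subrepresentation of $\Theta_u$ contains $v_0$. So the subrepresentation $\pi_u\subset\Theta_u$ generated by $v_0$ is absolutely irreducible, and it is admissible. The Hecke relation for $\sigma_0$ involves only a finite dimensional subspace, so $\pi_u$ is supersingular for large $e$. For the same reason $\pi_u$ contains any given finite dimensional subspace of $\pi_0$, with the same action of $\Pi$, for large $e$.

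{\it Step 2: For large $e$ we have $\rk(\pi_u)>0$.} Let $\mu$ be a column vector whose entries form a basis of $\DD_\KK(\pi_0)$. We view it as a vector of functionals on $\Theta^\vee$, scaled so that $v(\mu)=0$. By Lemma \ref{sep} we have $\mu=B\Phi\mu$ for a matrix $B$ over $\KK$. Let $\Phi_u$ be the operator (\ref{Phi}) for $\Theta_u$. Choose $c\ge0$ with $v(B)\ge c_0+p-c$, so that $v(B\Phi_u\nu)\ge pv(\nu)-c$ for all $u$ and $\nu$. Put $a=c+1$.

Let $e$ be so large that $\Pi_u=\Pi$ on $\Theta[a]$ and $\pi_u\supset\pi_0[a]$. Then $\Phi_u\mu=\Phi(\mu\circ\Pi_u\Pi)$ and $v(\mu\circ\Pi_u\Pi-\mu)\ge a$, so $v(B\Phi_u\mu-\mu)\ge pa-c>a$. The iterates $(B\Phi_u)^i\mu$ therefore converge to some $\mu_u=B\Phi_u\mu_u$ with $v(\mu_u-\mu)\ge a$. In particular $\mu_u\ne0$.

Let $b$ be the infimum of the valuations of $\mu_u$ on the annihilator of $\pi_u$ in $\Theta^\vee$. Since $\pi_u\supset\pi_0[a]$ we have $b\ge a$. Since the annihilator is $G$-stable, the equation $\mu_u=B\Phi_u\mu_u$ gives $b\ge pb-c$. So $b=\infty$. Thus $\DD_\KK(\pi_u)\ne0$, that is, $\rk(\pi_u)>0$.

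{\it Step 3: Choice of $u$.} Fix $e\ge e_0$ large enough for Steps 1 and 2 and for the given $n$. The group $1+\E_e$, taken over $\Fb$, is a complete metric space in which the cosets of the $1+\E_{e'}$, for $e'\ge e$, form a basis of open sets. For $C\in\mathbb N$ put
$${\mathcal Z}_C=\{u\in1+\E_e\ |\ \dim\pi_u[\ell]\le C\ell^d\mbox{ for all }\ell\ge1\}.$$
Let $\pi_{u,R}\subset\pi_u$ be the span of the $gv_0$, with $g$ a product of at most $R$ elements of $K\cup J$. Then ${\mathcal Z}_C$ is defined by the conditions $\dim(\pi_{u,R}\cap\Theta[\ell])\le C\ell^d$ for all $R$ and $\ell$. Each of them is a constructible condition on finitely many coordinates of $u$. In particular ${\mathcal Z}_C$ is closed.

Assume that ${\mathcal Z}_C$ contains a coset $(1+\E_{e'})u_1$. As $\Fb$ is algebraically closed, these constructible conditions then also hold at the generic point $u$ of the coset. By Step 2 and Lemma \ref{basic}(b), $\Supp\pi_u$ is equidimensional of dimension $d$. By Proposition \ref{generic}, $\pi_u$ has few relations. By Proposition \ref{planes} we get $\Supp\pi_u\subset\Sigma$. After extending scalars to an algebraic closure, this contradicts Proposition \ref{ss}.

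So all ${\mathcal Z}_C$ are nowhere dense. By Baire's theorem there is a $u$ over $\Fb$ which lies in none of them. Then $\pi=\pi_u$ has Gelfand--Kirillov dimension $>d$. By Step 2 and Lemma \ref{basic}(b) we have $\rk(\pi)=\infty$. As $\pi$ is a subquotient of $\Omega_u$, Theorem \ref{HN} gives $\dim\D(\pi)=\infty$.\ep

\end{document}
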